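\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\bC{\mathbb{C}}
\def\bR{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}
\title[Calder\'on problem with measurable coefficients]{The Calder\'on problem for coefficients piecewise analytic in one variable and measurable in the others}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniqueness in the Calder\'on problem on Lipschitz domains, in any dimension $d\ge2$, for real or complex conductivities which are piecewise analytic in a single variable and merely measurable in the remaining $d-1$ variables. The interfaces are Lipschitz and unknown. The corresponding results for local data and for the Lam\'e system are also obtained. We further show that two bounded measurable real conductivities with the same boundary data coincide as soon as their difference is analytic in one variable.
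\end{abstract}

\maketitle

\section{Introduction}

We study the inverse boundary value problem for the equation
\begin{equation}\label{eq1.1}
\Div(\gamma Du)=0
\end{equation}
in a bounded Lipschitz domain $\Omega\subset\bR^d$, $d\ge2$, and its analogue in isotropic elasticity. Calder\'on \cite{Ca} asked whether a bounded measurable conductivity $\gamma\ge\delta>0$ is determined by the Dirichlet-to-Neumann map $u|_{\partial\Omega}\mapsto\gamma\,\partial u/\partial n$. In the plane the answer is yes \cite{AP}. In three dimensions a counterexample was recently given in \cite{OA1}. Thus some structure has to be imposed, and the question is how little suffices.

Kohn and Vogelius \cite{KV1,KV2} proved uniqueness for conductivities which are analytic, or piecewise analytic, in all variables. We show that $d-1$ of these variables require no regularity at all. Write $x=(x_1,x')$. Our main result, Theorem \ref{thm2}, says that $\gamma$ is determined among all conductivities which are piecewise analytic in $x_1$ and merely measurable in $x'$. Examples are
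\begin{equation}\label{eq1.2}
\gamma(x)=\exp\big(a_0(x')+a_1(x')x_1+\cdots+a_m(x')x_1^m\big),\qquad a_i\in L_\infty(\bR^{d-1}),
\end{equation}
and conductivities which are given by different expressions of this kind in layers separated by unknown Lipschitz graphs. The class also contains laminates which are arbitrary across the layers and uniformly analytic along them. Its members may be nowhere continuous and need not belong to any $W^s_p$ with $s>0$. The result is local along lines: data on a part of the boundary determine $\gamma$ near segments in the $x_1$ direction issuing from that part, with no assumption elsewhere (Theorem \ref{thm1}). Both theorems also hold for complex conductivities and for the two Lam\'e parameters. For real conductivities without interfaces, only the difference $\gamma_1-\gamma_2$ has to be analytic in $x_1$ (Theorem \ref{thm3}).

Much work has gone into lowering the regularity needed for uniqueness when $d\ge3$. Sylvester and Uhlmann \cite{SU1} treated smooth conductivities, and Lipschitz conductivities were reached in \cite{HT,CR}. Very recently Liu \cite{Liu} obtained a range of H\"older classes for $d=3$. Chen, Jiang, Liu, and Tao \cite{CJLT} proved uniqueness in $W^1_2$, and in $W^s_p$ for $s-d/p>\sqrt3-1$, and they gave counterexamples for $sp<1/2$. For smooth coefficients, the anisotropic problem with local data was solved in \cite{OA2} (see also \cite{CFKU}), and the three-dimensional problem for the Lam\'e system in \cite{OA3}. Quasi-analytic smooth metrics are considered in \cite{CJLT2}. For discontinuous coefficients we refer to \cite{KV2,Is} and, in elasticity, to \cite{BFV}. These uniqueness theorems assume some regularity in every direction, at least away from the interfaces, and none of them covers \eqref{eq1.2}.

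The closest results to ours concern determination at the boundary. Brown \cite{Br} recovered the boundary values of $\gamma$ without tangential smoothness, which settles the case $m=0$ of \eqref{eq1.2}. The recovery of normal derivatives in \cite{KV1,SU2,NT,NU,PV} uses tangential regularity as well. Alessandrini \cite{Al} needed smoothness or piecewise analyticity only of the difference $\gamma_1-\gamma_2$, but in all variables, and for conductivities in $W^1_p$, $p>d$. To our knowledge, neither the determination of all derivatives in one direction nor the Kohn--Vogelius theorem was known for coefficients which are only measurable in the other directions.

The main difficulty is the following. If $\gamma_1-\gamma_2$ vanishes to order $k$ on an interface, then solutions concentrated at scale $r$ detect it through a term of size $r^k$. One therefore needs solutions whose tails decay at an arbitrarily high polynomial rate. They are usually obtained from a parametrix, or by perturbing harmonic multipoles as in \cite{Al}. For measurable coefficients, the error in such a construction tends to zero at no particular rate. We obtain the solutions by counting dimensions instead. By the Caccioppoli and Poincar\'e inequalities, the energy of a solution drops by a large factor across a dyadic annulus, provided that a fixed number of linear conditions is imposed. The number of annuli is unbounded as $r\to0$. Nevertheless, a determinant argument shows that, along a sequence of scales, every family of a fixed size contains a rapidly decaying combination (Lemma \ref{lem_decay}). This holds for arbitrary bounded measurable elliptic coefficients, and it uses no unique continuation.

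The use of determinants to select good scales comes from the work of Colding and Minicozzi \cite{CM}, Li \cite{Li}, and Li and Wang \cite{LW} on solutions of polynomial growth. The estimate across one annulus is of the kind used in \cite{BH}. Arguments modulo finitely many dimensions have appeared in inverse problems in \cite{HPS,CJLT}. Once an interface has been crossed, we move on to the next one by continuing Green operators, in the spirit of \cite{KV2,Is}. Here we need unique continuation only in the $x_1$ direction.

The paper is organized as follows. Section \ref{sec2} contains the notation and the main results. In Section \ref{sec3} we derive an integral identity for sources placed in the region which is already known. The rapidly decaying solutions are constructed in Section \ref{sec4} and used in Section \ref{sec5} to determine the coefficients to infinite order on an interface. The main theorems are proved in Section \ref{sec6}. In the Appendix we prove unique continuation in the $x_1$ direction.

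\section{Notation and main results}\label{sec2}

\subsection{Notation}
We regard the $x_1$ direction $e_1$ as vertical, and we write $\ell_{x'}=\bR\times\{x'\}$. A \emph{box} is a set $Q=(a,b)\times B'$, where $B'$ is an open ball in $\bR^{d-1}$. By $B_r$ we denote the ball in $\bR^d$ of radius $r$ centered at the origin. The product $\xi\cdot\eta$ of complex vectors or matrices is bilinear, and $\|\cdot\|$ is the $L_2$ norm. The letter $N$ denotes constants which may change from line to line.

We consider operators $Lu=-\Div(ADu)$ of one of the following two types, which is fixed throughout.
\begin{itemize}
\item[(C)] The function $u$ takes values in $\bC$, and $A\xi=\gamma\xi$, where
$$\operatorname{Re}\gamma\ge\delta,\qquad |\gamma|\le\delta^{-1}.$$
\item[(E)] The function $u$ takes values in $\bC^d$, and $A\xi=\lambda(\operatorname{tr}\xi)I+\mu(\xi+\xi^T)$, where
$$\operatorname{Re}\mu\ge\delta,\qquad \operatorname{Re}(d\lambda+2\mu)\ge\delta,\qquad|\lambda|+|\mu|\le\delta^{-1}.$$
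\end{itemize}
A \emph{coefficient} is a measurable $A$ of this form for some $\delta>0$. We have $A\xi\cdot\eta=\xi\cdot A\eta$ and, by Korn's inequality in case (E),
\begin{equation}\label{coer}
\|Du\|^2\le N\operatorname{Re}\int ADu\cdot D\bar u\,dx\qquad\text{for }u\in H^1_0.
\end{equation}

Let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. Let $H^{1/2}_\Gamma$ be the closure in $H^{1/2}(\partial\Omega)$ of the traces of $C_0^\infty(\bR^d)$ functions whose supports meet $\partial\Omega$ only in $\Gamma$. The local Dirichlet-to-Neumann map is given by
$$
\langle\Lambda^\Gamma_Af,g\rangle=\int_\Omega ADu\cdot Dv\,dx,\qquad f,g\in H^{1/2}_\Gamma,
$$
where $u,v\in H^1(\Omega)$ have the traces $f,g$ and $Lu=0$ in $\Omega$. For $\Gamma=\partial\Omega$ we write $\Lambda_A$.

A point of $\partial\Omega$, or of a Lipschitz graph $\{x_1=\phi(x')\}$, is \emph{transversal} if the surface has a tangent plane there whose unit normal $\nu$ satisfies $\nu_1\ne0$. By Rademacher's theorem and the area formula, for a.e.\ $x'$ all points of the surface which lie on $\ell_{x'}$ are transversal.

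For a box $Q$, let $\cS(Q)$ be the set of Borel functions $f$ on $Q$ such that $f(\cdot,x')$ is infinitely differentiable for each $x'$ and $\sup_Q|D_1^kf|<\infty$ for each $k\ge0$. We write $f\in\cA(Q)$ if in addition, for some $C$,
$$
\sup_Q|D_1^kf|\le C^{k+1}k!,\qquad k=0,1,2,\ldots.
$$
No regularity in $x'$ is required in either case.

\begin{definition}\label{def1}
Let $A$ be a coefficient in $\Omega$. A point $x\in\overline\Omega$ is \emph{regular} for $A$ if there are a box $Q=(a,b)\times B'$ containing $x$ and coefficients $A^\pm\in\cA(Q)$ such that one of the following holds.
\begin{enumerate}
\item[(i)] $x\in\partial\Omega$, and $A=A^+$ a.e.\ in $Q\cap\Omega$.
\item[(ii)] $Q\subset\Omega$, and for some Lipschitz function $\phi$ on $B'$ we have $A=A^\pm$ a.e.\ in $\{y\in Q:\pm(y_1-\phi(y'))>0\}$. The case $A^+=A^-$ is allowed.
\end{enumerate}
We say that $A$ is \emph{piecewise analytic in $x_1$} if, for a.e.\ $x'$, all points of $\overline\Omega\cap\ell_{x'}$ are regular for $A$.
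\end{definition}

\subsection{Main results}
Our first result is local.

\begin{theorem}\label{thm1}
Let $A_1$ and $A_2$ be coefficients in $\Omega$ with $\Lambda^\Gamma_{A_1}=\Lambda^\Gamma_{A_2}$. Let $\ell$ be a closed vertical segment with an endpoint $z\in\Gamma$, such that $z$ is transversal and $\ell\setminus\{z\}\subset\Omega$. If all points of $\ell$ are regular for both $A_1$ and $A_2$, then $A_1=A_2$ a.e.\ in the intersection of $\Omega$ with a neighborhood of $\ell$.
\end{theorem}

With data on the whole boundary we obtain global uniqueness.

\begin{theorem}\label{thm2}
Let $\Omega\subset\bR^d$, $d\ge2$, be a bounded Lipschitz domain, and let $A_1$ and $A_2$ be coefficients, both of type {\rm(C)} or both of type {\rm(E)}, which are piecewise analytic in $x_1$. If $\Lambda_{A_1}=\Lambda_{A_2}$, then $A_1=A_2$ a.e.\ in $\Omega$.
\end{theorem}

\begin{remark}
The interfaces of $A_1$ and $A_2$ need not be related in any way. Coefficients which are piecewise analytic in all variables up to piecewise $C^1$ interfaces are covered, for every choice of the vertical direction. Indeed, the edges of the interfaces and their points with a vertical tangent plane project onto a null set of $x'$.
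\end{remark}

In the next theorem the conductivities themselves are only measurable, in all variables.

\begin{theorem}\label{thm3}
Let $\gamma_1$ and $\gamma_2$ be real coefficients of type {\rm(C)} with $\Lambda^\Gamma_{\gamma_1}=\Lambda^\Gamma_{\gamma_2}$. Let $Q$ be a box with $Q\cap\partial\Omega\subset\Gamma$, and suppose that $\gamma_1-\gamma_2=w$ a.e.\ in $Q\cap\Omega$, where $w\in\cS(Q)$. Then, for a.e.\ $x'$,
$$
D_1^kw=0\quad\text{on }Q\cap\partial\Omega\cap\ell_{x'},\qquad k=0,1,2,\ldots.
$$
In particular, if $\overline\Omega\subset Q$ and $w(\cdot,x')$ is analytic, or belongs to a quasi-analytic class, for a.e.\ $x'$, then $\gamma_1=\gamma_2$ a.e.\ in $\Omega$.
\end{theorem}

\begin{remark}
By \cite{OA1}, Theorem \ref{thm2} fails for $d=3$ if the condition in $x_1$ is dropped as well. We do not know whether analyticity in $x_1$ can be replaced with infinite differentiability in $x_1$.
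\end{remark}

\section{Auxiliary results}\label{sec3}

We shall use the Caccioppoli inequality in the following form. Let $\eta$ be a real cutoff function such that $\eta u\in H^1_0$, and suppose that $Lu=\Div g$ near the support of $\eta$. Testing the equation with $\eta^2\bar u$ and applying \eqref{coer} to $\eta u$, we get
\begin{equation}\label{cacc}
\|\eta Du\|\le N\big\||D\eta|\,u\big\|+N\|\eta g\|.
\end{equation}
The next lemma is proved in the Appendix.

\begin{lemma}\label{lem_ucp}
Let $Q=(a,b)\times B'$ be a box and $A\in\cA(Q)$ be a coefficient. If $u\in H^1_{\rm loc}(Q)$ satisfies $Lu=0$ in $Q$ and vanishes in $(a,a')\times B'$ for some $a'>a$, then $u=0$ in $Q$.
\end{lemma}

For the rest of this section and in Sections \ref{sec5} and \ref{sec6}, $A_1$ and $A_2$ are coefficients with $\Lambda^\Gamma_{A_1}=\Lambda^\Gamma_{A_2}$, and $L_1$ and $L_2$ are the corresponding operators. Given a box $Q_0$ with $Q_0\cap\partial\Omega\subset\Gamma$, set
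$$
\cO=\Omega\cup Q_0,\qquad U_0=Q_0\setminus\overline\Omega.
$$
We extend $A_1$ and $A_2$ to $\cO$ by the same real constant coefficient, and we put $W=A_1-A_2$. Let $G_j:H^{-1}(\cO)\to H^1_0(\cO)$ be the inverse of $L_j$. It is symmetric, that is, $\langle f,G_jg\rangle=\langle g,G_jf\rangle$.

Let $\cE$ be the largest open subset of $\cO$ in which $W=0$ a.e. Let $\cK$ be the largest open subset of $\cE$ with the following property:
\begin{equation}\label{defK}
u\in H^1_{\rm loc}(\cE),\quad L_1u=0\text{ in }\cE,\quad u=0\text{ in }U_0\qquad\Longrightarrow\qquad u=0\text{ in }\cK.
\end{equation}
Such a set exists because the property is preserved under unions. It contains $U_0$, and it does not change when $A_1$ and $A_2$ are interchanged. We think of $\cK$ as the known region.

\begin{lemma}\label{lem_id}
If $f_1,f_2\in H^{-1}(\cO)$ have compact supports in $\cK$ and $u_j=G_jf_j$, then
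\begin{equation}\label{ident}
\int_\cO WDu_1\cdot Du_2\,dx=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $g\in C_0^\infty(U_0)$ and $u=G_1g$. Then $L_1u=0$ in $\Omega$. The trace of $u$ on $\partial\Omega$ belongs to $H^{1/2}_\Gamma$, since $\cO\cap\partial\Omega\subset\Gamma$. Define $v=u$ outside $\Omega$, and in $\Omega$ let $v$ be the solution of $L_2v=0$ with the same trace as $u$. Then $v\in H^1_0(\cO)$. By the equality of the boundary maps,
$$
\int_\cO A_2Dv\cdot D\varphi\,dx=\int_\cO A_1Du\cdot D\varphi\,dx,\qquad\varphi\in C_0^\infty(\cO).
$$
Hence $v=G_2g$, and $(G_1-G_2)g=0$ in $U_0$.

For any $f\in H^{-1}(\cO)$ we have $L_1(G_1-G_2)f=0$ in $\cE$. Thus \eqref{defK} gives $(G_1-G_2)g=0$ in $\cK$. If $f$ has compact support in $\cK$, then
$$
\langle g,(G_1-G_2)f\rangle=\langle f,(G_1-G_2)g\rangle=0
$$
for all $g\in C_0^\infty(U_0)$. So $(G_1-G_2)f$ vanishes in $U_0$, and by \eqref{defK} it vanishes in $\cK$. Finally, the integral in \eqref{ident} equals
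$$
\langle f_1,G_2f_2\rangle-\langle f_2,G_1f_1\rangle=\langle f_1,(G_2-G_1)f_2\rangle=0.
$$
The lemma is proved.
\end{proof}

\section{Rapidly decaying solutions}\label{sec4}

In this section $\cO$ is any bounded open set containing the origin, and $L$ is any system in divergence form with bounded measurable coefficients which satisfies \eqref{coer} on $H^1_0(\cO)$.

\begin{lemma}\label{lem_decay}
For every $m\ge0$ there exist an integer $M$, a constant $N$, and a sequence of radii $r\to0$ with the following property. If $r$ belongs to this sequence and $u_1,\ldots,u_M\in H^1_0(\cO)$ satisfy $Lu_i=0$ in $\cO\setminus\overline{B_r}$, then there is a unit vector $c\in\bR^M$ such that $u=\sum_ic_iu_i$ satisfies
\begin{equation}\label{decay}
\int_{\cO\setminus B_r}\Big(\frac{|x|}r\Big)^m|Du|^2\,dx\le N\int_{\cO\setminus B_r}|Du|^2\,dx.
\end{equation}
\end{lemma}

\begin{proof}
Fix $r_0$ with $\overline{B_{r_0}}\subset\cO$, and set $r_l=2^{-l}r_0$ and $K=2^m$. Let $X_l$ be the space of $u\in H^1_0(\cO)$ with $Lu=0$ in $\cO\setminus\overline{B_{r_l}}$, so that $X_{l+1}\subset X_l$. We regard $X_l$ as a real vector space, and all dimensions below are real. Consider the quadratic forms
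$$
E_l(u)=\int_{\cO\setminus B_{r_l}}|Du|^2\,dx,\qquad P_l(u)=\sum_{i=0}^lK^{l-i}E_i(u).
$$
For suitable constants $C_l$, they satisfy
\begin{equation}\label{rec}
E_l\le E_{l+1},\qquad P_{l+1}=E_{l+1}+KP_l,\qquad E_l\le P_l\le C_lE_l.
\end{equation}
Splitting $\cO\setminus B_{r_l}$ into $\cO\setminus B_{r_0}$ and dyadic annuli, we see that for $r=r_l$ the left-hand side of \eqref{decay} is at most $NP_l(u)$, with $N$ independent of $l$.

\emph{Step 1: one annulus.} Put $\theta=1/(4K)$. We claim that there is an integer $q$, independent of $l$, such that
\begin{equation}\label{onestep}
E_l\le\theta E_{l+1}\quad\text{on a subspace of $X_{l+1}$ of codimension at most }q.
\end{equation}
Let $\eta$ be a cutoff function which vanishes near $\overline{B_{r_{l+1}}}$, equals one outside $B_{r_l}$, and satisfies $|D\eta|\le N/r_l$. By \eqref{cacc},
$$
E_l(u)\le Nr_l^{-2}\int_{B_{r_l}\setminus B_{r_{l+1}}}|u|^2\,dx,\qquad u\in X_{l+1}.
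$$
Let $0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$ be the Neumann eigenvalues of the Laplacian in the annulus $\{1/2<|x|<1\}$. Suppose that each component of $u(r_l\,\cdot)$ is orthogonal there to the first $n$ eigenfunctions. Then the right-hand side is at most $N\sigma_n^{-1}E_{l+1}(u)$. Since $\sigma_n\to\infty$, the claim follows.

\emph{Step 2: determinants.} Fix $M\ge q$ with $2^{M-1}\ge(4K)^q$. Call $l$ \emph{bad} if $P_l-2E_l$ is positive definite on some $M$-dimensional subspace of $X_l$. If $l$ is not bad, then any $M$ elements of $X_l$ have a combination $u$, with a unit vector of coefficients, such that $P_l(u)\le2E_l(u)$. This gives \eqref{decay} with $r=r_l$. Hence it suffices to show that infinitely many $l$ are not bad.

For bad $l$, set
$$
\Delta_l=\sup_V\frac{\det(P_l|_V)}{\det(E_l|_V)},
$$
where $V$ runs over the $M$-dimensional subspaces of $X_l$ on which $E_l$ is positive definite, and both determinants are computed in the same basis. By \eqref{rec}, such subspaces exist and $1\le\Delta_l<\infty$. We shall prove that
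\begin{equation}\label{half}
\Delta_{l+1}\le\Delta_l/2\qquad\text{if $l$ and $l+1$ are bad.}
\end{equation}
Since $\Delta_l\ge1$, it is then impossible that all large $l$ are bad.

Let $V$ be admissible for $\Delta_{l+1}$, and let $V_0\subset X_{l+1}$ be an $M$-dimensional subspace on which $P_{l+1}-2E_{l+1}$ is positive definite. On $V+V_0$ the forms $P_{l+1}$ and $E_{l+1}$ have the same null space, which meets $V$ and $V_0$ trivially. On the quotient by this null space, let $\kappa_1\ge\kappa_2\ge\cdots$ be the eigenvalues of $P_{l+1}$ relative to $E_{l+1}$. By the min-max principle,
$$
\kappa_M>2,\qquad\frac{\det(P_{l+1}|_V)}{\det(E_{l+1}|_V)}\le\kappa_1\cdots\kappa_M.
$$
Let $V'\subset X_{l+1}$ be spanned by representatives of the first $M$ eigenvectors. On $V'$ we have $E_{l+1}\le P_{l+1}/2$, so that $P_{l+1}\le2KP_l$ there by \eqref{rec}. In particular $P_l$, and hence $E_l$, is positive definite on $V'$. By \eqref{rec} and \eqref{onestep}, the eigenvalues of $E_l$ relative to $E_{l+1}$ on $V'$ are at most one, and at least $M-q$ of them are at most $\theta$. Therefore, with all determinants taken on $V'$,
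\begin{align*}
\kappa_1\cdots\kappa_M=\frac{\det P_{l+1}}{\det E_{l+1}}&\le(2K)^M\,\frac{\det P_l}{\det E_l}\,\frac{\det E_l}{\det E_{l+1}}\\
&\le(2K)^M\theta^{M-q}\Delta_l=2^{-M}(4K)^q\Delta_l\le\Delta_l/2.
\end{align*}
Taking the supremum over $V$ gives \eqref{half}. The lemma is proved.
\end{proof}

\section{Determination on an interface}\label{sec5}

We return to the setting of Section \ref{sec3}. Suppose that $0\in\cO$, and let $\nu$ be a unit vector and $k\ge0$ an integer. For $\rho>0$ write
$$
\cO^\rho=\rho^{-1}\cO,\qquad A_j^\rho(x)=A_j(\rho x),\qquad W^\rho(x)=\rho^{-k}W(\rho x),
$$
and let $L_j^\rho$ be the operator with the coefficient $A_j^\rho$. The next two propositions are proved under the following assumptions.
\begin{itemize}
\item[(H1)] Every compact subset of $\{x\cdot\nu<0\}$ is contained in $\rho^{-1}\cK$ for all small $\rho$.
\item[(H2)] We have $|W(x)|\le N|x|^k$ a.e.\ in $\cO$, and, locally in measure as $\rho\to0$,
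$$
W^\rho(x)\to(x\cdot\nu)^k1_{\{x\cdot\nu>0\}}W^0
$$
for some constant $W^0$.
\end{itemize}
Here $W^0$ has the algebraic form in (C) or (E), with parameters $h$ or $(h_\lambda,h_\mu)$ in place of $\gamma$ or $(\lambda,\mu)$. Note that $|W^\rho(x)|\le N|x|^k$. Also, \eqref{ident} holds for the dilated objects, for sources with compact supports in $\rho^{-1}\cK$.

\begin{proposition}\label{prop1}
Assume {\rm(H1)} and {\rm(H2)}. Suppose that, for $j=1,2$, $A_j^\rho$ converges to a constant coefficient $A_j^0$ locally in measure in $\{x\cdot\nu>0\}$. Then $W^0=0$.
\end{proposition}

\begin{proof}
Let $L_j^0$ be the operator with the coefficient $A_j^0$, and put $s=k+d+2$. Let $V_j$ be smooth solutions of $L^0_jV_j=0$ in $\{x\cdot\nu>-3\}$ such that
\begin{equation}\label{Vdecay}
|V_j|+|DV_j|\le N(1+|x|)^{-s}\qquad\text{for }x\cdot\nu\ge-2.
\end{equation}
We first prove that
\begin{equation}\label{J}
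J:=\int_{\{x\cdot\nu>0\}}(x\cdot\nu)^kW^0DV_1\cdot DV_2\,dx=0.
\end{equation}
Let $M$ be the integer from Lemma \ref{lem_decay}, applied with $m=k$ to the uncoupled system $(u_1,u_2)\mapsto(L_1u_1,L_2u_2)$. Let $R\ge4$ and $\sigma=R^{-k-1}$. The constants $N$ below may depend on $M$, but not on $R$ or $\rho$.

\emph{Step 1: cutting off.} Take $\chi\in C_0^\infty(B_1)$ with $\chi=1$ in $B_{1/2}$. Take a smooth function $\zeta$ on $\bR$ with $\zeta=0$ on $(-\infty,-2]$ and $\zeta=1$ on $[-1,\infty)$. Set
$$
v_j=\chi(x/R)\zeta(x\cdot\nu)V_j\in C_0^\infty(B_R),\qquad g_j=L_j^0v_j.
$$
By \eqref{Vdecay}, $\|Dv_j\|\le N$, and $|g_j|\le NR^{-s}$ in $\{x\cdot\nu>-1\}$. Let $\omega\ge0$ be a fixed smooth function with unit integral, supported in the unit ball centered at $-2\nu$, and put
$$
g_j^+=g_j1_{\{x\cdot\nu>-1\}}-\omega\int_{\{x\cdot\nu>-1\}}g_j\,dx.
$$
Then $g_j-g_j^+$ is supported in $\overline{B_R}\cap\{x\cdot\nu\le-1\}$. The function $g_j^+$ vanishes outside $B_R$, has zero mean, and satisfies $\|g_j^+\|\le NR^{d-s}$. By the Poincar\'e inequality,
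\begin{equation}\label{err}
|\langle g_j^+,\varphi\rangle|\le NR^{d+1-s}\|D\varphi\|_{L_2(B_R)}=N\sigma\|D\varphi\|_{L_2(B_R)}.
\end{equation}
Finally, fix $\varepsilon=\varepsilon(R)\in(0,1)$ so small that $\|Dv_j\|_{L_2(\{|x\cdot\nu|<\varepsilon\})}\le\sigma$ for $j=1,2$.

\emph{Step 2: solutions with sources in the known region.} Take a unit vector $\tau\perp\nu$. For $i=1,\ldots,M$, let $v_{j,i}$, $g_{j,i}$, and $g^+_{j,i}$ be the translates of $v_j$, $g_j$, and $g^+_j$ by $3iR\tau$. Translates with different $i$ have disjoint supports, all contained in $\overline{B_{R'}}$, where $R'=(3M+1)R$. Let $\rho=r/R'$, where $r$ is a small radius from Lemma \ref{lem_decay}. With $F_{j,i}=(A_j^\rho-A_j^0)Dv_{j,i}$, we have $L_j^\rho v_{j,i}=g_{j,i}-\Div F_{j,i}$. Define $u_{j,i}\in H^1_0(\cO^\rho)$ by
$$
L_j^\rho u_{j,i}=g_{j,i}-g^+_{j,i}-\Div\big(F_{j,i}1_{\{x\cdot\nu\le-\varepsilon\}}\big).
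$$
The right-hand side is supported in $\overline{B_{R'}}\cap\{x\cdot\nu\le-\varepsilon\}$. By (H1), this set lies in $\rho^{-1}\cK$ for small $\rho$. Moreover,
$$
L_j^\rho(v_{j,i}-u_{j,i})=g^+_{j,i}-\Div\big(F_{j,i}1_{\{x\cdot\nu>-\varepsilon\}}\big).
$$
By the choice of $\varepsilon$ and the convergence of $A_j^\rho$, the $L_2$ norm of $F_{j,i}$ in $\{x\cdot\nu>-\varepsilon\}$ is at most $N\sigma$ for small $\rho$. Thus \eqref{err} and \eqref{coer} give
\begin{equation}\label{close}
\|D(u_{j,i}-v_{j,i})\|\le N\sigma.
\end{equation}

\emph{Step 3: removing the tails.} We apply Lemma \ref{lem_decay} to the $M$ pairs $(u_{1,i},u_{2,i})$, after undoing the dilation. It gives a unit vector $c\in\bR^M$, which may depend on $\rho$. Put $u_j^c=\sum_ic_iu_{j,i}$ and $v_j^c=\sum_ic_iv_{j,i}$. Since $v_j^c=0$ outside $B_{R'}$, it follows from \eqref{decay} and \eqref{close} that
$$
\int_{\cO^\rho\setminus B_{R'}}|x|^k\big(|Du^c_1|^2+|Du^c_2|^2\big)\,dx\le NR^k\sigma^2.
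$$
In $B_{R'}$ we have $|W^\rho|\le NR^k$. Hence, by \eqref{close} and the bound $\|Dv_j^c\|\le N$,
$$
\Big|\int_{\cO^\rho}W^\rho Du^c_1\cdot Du^c_2\,dx-\int W^\rho Dv_1^c\cdot Dv_2^c\,dx\Big|\le NR^k\sigma=N/R.
$$
The first integral is zero by Lemma \ref{lem_id}. The second one equals
$$
\sum_{i=1}^Mc_i^2\int W^\rho Dv_{1,i}\cdot Dv_{2,i}\,dx.
$$
Let $\rho\to0$. By (H2) and $\tau\perp\nu$, each of these $M$ integrals tends to the same number
$$
J_R=\int_{\{x\cdot\nu>0\}}(x\cdot\nu)^kW^0Dv_1\cdot Dv_2\,dx.
$$
Since $\sum_ic_i^2=1$, we get $|J_R|\le N/R$. By \eqref{Vdecay}, $J_R\to J$ as $R\to\infty$. This proves \eqref{J}.

\emph{Step 4: choice of $V_j$.} Let $\Phi$ be the fundamental solution of the Laplacian, and let
$$
p(x)=(\nu\cdot D)^s\Phi(x+3\nu).
$$
This is a real harmonic function in $\{x\cdot\nu>-3\}$, and $|D^ip|\le N(1+|x|)^{-s-i}$ for $x\cdot\nu\ge-2$ and $i\le2$. Moreover, $p(t\nu)$ is a nonzero multiple of $(t+3)^{2-d-s}$. Hence neither $\nu\cdot Dp$ nor $D^2p$ vanishes identically in $\{x\cdot\nu>0\}$.

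In case (C), we take $V_1=V_2=p$. Then $W^0DV_1\cdot DV_2=h|Dp|^2$, and \eqref{J} gives $h=0$.

In case (E), we first take $V_1=V_2=Dp$. Then $W^0DV_1\cdot DV_2=2h_\mu|D^2p|^2$, so that $h_\mu=0$. Next, with $\lambda_j$ and $\mu_j$ the parameters of $A_j^0$, we take the Papkovich--Neuber solutions
$$
V_j=(\lambda_j+3\mu_j)\,p\,\nu-(\lambda_j+\mu_j)(x\cdot\nu)Dp.
$$
They satisfy \eqref{Vdecay}, and
$$
\Div V_j=2\mu_j\,\nu\cdot Dp,\qquad\Delta V_j=-2(\lambda_j+\mu_j)D(\nu\cdot Dp).
$$
Thus $\mu_j\Delta V_j+(\lambda_j+\mu_j)D\Div V_j=0$, that is, $L_j^0V_j=0$. Now $W^0DV_1\cdot DV_2=4h_\lambda\mu_1\mu_2(\nu\cdot Dp)^2$, and \eqref{J} gives $h_\lambda=0$. The proposition is proved.
\end{proof}

For real conductivities the convergence of $A_j^\rho$ is not needed. The proof combines Lemma \ref{lem_decay} with the monotonicity inequality for the boundary map, as in the method of localized potentials; cf.\ \cite{KSS,Ge}.

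\begin{proposition}\label{prop2}
Assume {\rm(H1)} and {\rm(H2)}. If $A_j=\gamma_j$ are real coefficients of type {\rm(C)}, then $W^0=0$.
\end{proposition}

\begin{proof}
Suppose that $W^0=h\ne0$. Interchanging $\gamma_1$ and $\gamma_2$ if necessary, we may assume that $h>0$. Let $f\in H^{-1}(\cO)$ be real with compact support in $\cK$, and let $u=G_1f$ and $v=G_2f$. Then $L_2(u-v)=\Div(WDu)$. Using first \eqref{ident} and then this equation, we get
\begin{equation}\label{mono}
\int_\cO W|Du|^2\,dx=\int_\cO WDu\cdot D(u-v)\,dx=-\int_\cO\gamma_2|D(u-v)|^2\,dx\le0.
\end{equation}
We shall construct a solution which violates this inequality.

Let $M$ be the integer from Lemma \ref{lem_decay} for $L_1$ and $m=k+1$, and let $\rho$ be a small radius from that lemma. Denote
$$
B^\pm=\{x\in B_{1/2}:\pm x\cdot\nu>0\},\qquad\Pi=\{x\in B_{1/2}:x\cdot\nu=0\}.
$$
Fix real functions $\psi_1,\ldots,\psi_M\in C_0^\infty(B_{1/4})$ whose restrictions to $\Pi$ are linearly independent. For $\varepsilon\in(0,1/4)$, let $u_i$ minimize $\int\gamma_1^\rho|Du|^2\,dx$ among the functions $u\in H^1_0(\cO^\rho)$ such that
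$$
u(x-\varepsilon\nu)=\psi_i(x)\quad\text{for a.e. }x\in B^-.
$$
Then $\|Du_i\|\le N$, and $L_1^\rho u_i$ is supported in $\overline{B^-}-\varepsilon\nu$, a compact subset of $B_1\cap\{x\cdot\nu<0\}$. Lemma \ref{lem_decay} gives a unit vector $c$ such that $u=\sum_ic_iu_i$ satisfies
\begin{equation}\label{tail}
\int_{\cO^\rho}(1+|x|)^{k+1}|Du|^2\,dx\le N,
\end{equation}
where $N$ is independent of $\rho$ and $\varepsilon$.

The trace of $u(\cdot-\varepsilon\nu)$ on $\Pi$ is $\sum_ic_i\psi_i$. Its distance in $L_1(\Pi)$ from the constants is bounded below, uniformly over unit vectors $c$. By the trace and Poincar\'e inequalities in $W^1_1(B^+)$, and then by H\"older's inequality and \eqref{tail},
$$
N^{-1}\le\int_{B^+-\varepsilon\nu}|Du|\,dx\le N\sqrt\varepsilon+N\|Du\|_{L_2(B_1\cap\{x\cdot\nu>\varepsilon\})}.
$$
Thus we can fix $\varepsilon$ and $\kappa>0$, independent of $\rho$, so that
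\begin{equation}\label{lower}
\int_{B_1\cap\{x\cdot\nu>\varepsilon\}}|Du|^2\,dx\ge\kappa.
\end{equation}

Fix $R>1$. For small $\rho$, (H1) shows that $W^\rho=0$ a.e.\ in $B_R\cap\{x\cdot\nu\le-\varepsilon/2\}$. We recall the interior estimate of Meyers \cite{Me}. There is $q>2$, depending only on $d$ and $\delta$, such that the $L_q$ mean of the gradient of a solution to \eqref{eq1.1} over a ball is at most $N(d,\delta)$ times its $L_2$ mean over the doubled ball. Since $L_1^\rho u=0$ in $\cO^\rho\cap\{x\cdot\nu>-\varepsilon\}$, it follows that $Du$ is bounded in $L_q(B_R\cap\{x\cdot\nu>-\varepsilon/2\})$, uniformly in $\rho$. The convergence in (H2) is bounded in $B_R$, so it holds in $L_{q/(q-2)}(B_R)$. Using \eqref{lower} in $B_R$ and \eqref{tail} outside $B_R$, we obtain
$$
\liminf_{\rho\to0}\int_{\cO^\rho}W^\rho|Du|^2\,dx\ge h\varepsilon^k\kappa-N/R.
$$
For large $R$ the right-hand side is positive. By (H1), the dilated form of \eqref{mono} applies to $u$ for small $\rho$, and we have a contradiction. The proposition is proved.
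\end{proof}

We now apply the two propositions at almost every point of an interface.

\begin{lemma}\label{lem_flat}
Let $Q\subset\cO$ be a box. Let $Q^+=Q\cap\Omega$, or $Q^+=\{x\in Q:x_1>\phi(x')\}$ with a Lipschitz function $\phi$. Assume that $Q\setminus\overline{Q^+}\subset\cK$ and that one of the following holds.
\begin{enumerate}
\item[(a)] $A_j=A_j^+$ a.e.\ in $Q^+$ for some coefficients $A_j^+\in\cS(Q)$, and $W^+=A_1^+-A_2^+$.
\item[(b)] The $A_j$ are real and of type {\rm(C)}, and $W=W^+$ a.e.\ in $Q^+$ for some $W^+\in\cS(Q)$.
\end{enumerate}
Then, for a.e.\ $x'$, we have $D_1^kW^+=0$ on $Q\cap\partial Q^+\cap\ell_{x'}$ for all $k\ge0$.
\end{lemma}

\begin{proof}
We first make an observation on functions $f\in\cS(Q)$. Almost every $x'$ is a Lebesgue point of $f(t,\cdot)$ for all rational $t$. Since $f$ is uniformly Lipschitz in $x_1$, for such $x'$ every point of $Q\cap\ell_{x'}$ is a Lebesgue point of $f$.

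We use induction on $k$. Suppose that the assertion holds for the derivatives of order less than $k$. For a.e.\ $x'$, each point of $Q\cap\partial Q^+\cap\ell_{x'}$ is transversal and is a Lebesgue point of $D_1^kW^+$ and, in case (a), of $A_1^+$ and $A_2^+$. Take such a point as the origin, and let $\nu$ be the unit normal there which points into $Q^+$. The existence of the tangent plane gives (H1). It also shows that $1_{Q^+}(\rho x)\to1_{\{x\cdot\nu>0\}}$ for $x\cdot\nu\ne0$.

Let $\varepsilon\in(0,1)$ and let $x\ne0$ be sufficiently close to the origin. Since $\nu_1\ne0$, the line $\ell_{x'}$ contains two points $y^\pm$ with $y^\pm\cdot\nu=\pm\varepsilon|x|$ and $|y^\pm|\le N|x|$. We have $y^+\in Q^+$ and $y^-\notin Q^+$, so there is a point of $\partial Q^+$ between them. As $\varepsilon$ is arbitrary, we can choose $\hat x\in\partial Q^+\cap\ell_{x'}$ with
$$
x_1-\hat x_1=\frac{x\cdot\nu}{\nu_1}+o(|x|)\qquad\text{as }x\to0.
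$$
By the induction hypothesis, for a.e.\ $x'$ the derivatives $D_1^iW^+$ with $i<k$ vanish at $\hat x$. Taylor's formula on $\ell_{x'}$ and the boundedness of $D_1^{k+1}W^+$ then give
$$
W^+(x)=\frac1{k!}\Big(\frac{x\cdot\nu}{\nu_1}\Big)^kD_1^kW^+(x)+o(|x|^k)
$$
for a.e.\ $x$ near the origin, where the error term is uniform.

Since $\cK\subset\cE$, we have $W=W^+1_{Q^+}$ a.e.\ in $Q$. As the origin is a Lebesgue point of $D_1^kW^+$ and $W$ is bounded, (H2) holds with
$$
W^0=\frac{D_1^kW^+(0)}{k!\,\nu_1^k}.
$$
In case (a), $A_j^\rho\to A_j^+(0)$ locally in measure in $\{x\cdot\nu>0\}$. Therefore $W^0=0$, by Proposition \ref{prop1} in case (a) and by Proposition \ref{prop2} in case (b). The lemma is proved.
\end{proof}

\section{Proofs of the main theorems}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm3}]
Take $Q_0=Q$ in Section \ref{sec3}, and let $Q^+=Q\cap\Omega$. Then $Q\setminus\overline{Q^+}=U_0\subset\cK$, and the first assertion follows from Lemma \ref{lem_flat}(b). For the second one, note that every vertical line which meets $\Omega$ also meets $\partial\Omega$. On almost every such line, $w$ has a zero of infinite order and hence vanishes identically.
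\end{proof}

The proof of Theorem \ref{thm1} uses two more lemmas, which enlarge the known region.

\begin{lemma}\label{lem_cross}
Let $Q=(a,b)\times B'\subset\cO$, and let $Q^+$ be of one of the two forms in Lemma \ref{lem_flat}. Assume that, for some $a',b'\in(a,b)$,
\begin{equation}\label{slabs}
(b',b)\times B'\subset Q^+,\qquad\big((a,a')\times B'\big)\cap Q^+=\emptyset.
\end{equation}
If $Q\setminus\overline{Q^+}\subset\cK$ and $A_j=A_j^+$ a.e.\ in $Q^+$ for some coefficients $A_j^+\in\cA(Q)$, then $Q\subset\cK$.
\end{lemma}

\begin{proof}
By \eqref{slabs}, every line $\ell_{x'}$ with $x'\in B'$ meets $Q\cap\partial Q^+$. Lemma \ref{lem_flat}(a) and the analyticity in $x_1$ show that $A_1^+=A_2^+$ a.e.\ in $Q$. Hence $Q\subset\cE$.

Now let $u$ be as in \eqref{defK}. Then $u=0$ in $Q\setminus\overline{Q^+}$, so that $A_1Du=A_1^+Du$ a.e.\ in $Q$. Thus $\Div(A_1^+Du)=0$ in $Q$ and $u=0$ in $(a,a')\times B'$. By Lemma \ref{lem_ucp}, $u=0$ in $Q$. The maximality of $\cK$ gives $Q\subset\cK$.
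\end{proof}

\begin{lemma}\label{lem_step}
Let $x\in\Omega$ be regular for both $A_1$ and $A_2$. If $x-te_1\in\cK$ for all small $t>0$, then $x\in\cK$.
\end{lemma}

\begin{proof}
Choose a common box $Q=(a,b)\times B'$ in Definition \ref{def1}(ii), with coefficients $A_j^\pm$ and functions $\phi_j$, $j=1,2$. We say that $A_j$ has \emph{no jump} at $x$ if one can take $A_j^+=A_j^-$. In this case $\phi_j$ can be chosen freely. If the graph of $\phi_j$ does not pass through $x$, then $A_j$ has no jump at $x$. So we may assume that $\phi_j(x')=x_1$. Since $\cK$ is open, after increasing $a$ and shrinking $B'$ we have, for some $a'$ and $b'$,
\begin{equation}\label{bottom}
(a,a')\times B'\subset\cK,\qquad a<a'<\phi_j<b'<b\quad\text{in }B'.
\end{equation}

We treat three cases in turn, and we use the following consequence of each case in the next one. Suppose that the lemma is proved for a certain class of points. If a closed vertical segment consists of such points and its lower endpoint is in $\cK$, then the whole segment is in $\cK$. Indeed, otherwise the lemma would fail at the lowest point of the segment outside $\cK$.

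\emph{Case 1: neither coefficient has a jump at $x$.} We apply Lemma \ref{lem_cross} with $Q^+=(a',b)\times B'$.

\emph{Case 2: one of the coefficients has no jump at $x$.} We may then take $\phi_1=\phi_2=\phi$. All points of $Q$ below the graph of $\phi$ fall under Case 1, so by \eqref{bottom} they belong to $\cK$. We apply Lemma \ref{lem_cross} with $Q^+=\{y\in Q:y_1>\phi(y')\}$.

\emph{Case 3: the general case.} Let $\phi=\max\{\phi_1,\phi_2\}$. A point of $Q$ below the graph of $\phi$ lies on at most one of the graphs of $\phi_1$ and $\phi_2$, and so it falls under Case 2. By \eqref{bottom}, all these points belong to $\cK$. Above the graph of $\phi$ we have $A_j=A_j^+$ a.e.\ for both $j$. Thus Lemma \ref{lem_cross} applies again with $Q^+=\{y\in Q:y_1>\phi(y')\}$.

In each case we get $Q\subset\cK$. The lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
After a reflection, we may assume that $z$ is the lower endpoint of $\ell$. The inner normal at $z$ then satisfies $\nu_1>0$. Let
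$$
Q_0=(z_1-2t,z_1+2t)\times\{y':|y'-z'|<\varepsilon t\}.
$$
Choose first $\varepsilon$ small, depending on $\nu_1$, and then $t$ small. Then $Q_0\cap\partial\Omega\subset\Gamma$, and Definition \ref{def1}(i) holds in $Q_0$ for both coefficients. Moreover, $Q^+=Q_0\cap\Omega$ satisfies \eqref{slabs} with $a'=z_1-t$ and $b'=z_1+t$.

Define $\cO$ and $\cK$ as in Section \ref{sec3} with this $Q_0$. Since $Q_0\setminus\overline{Q^+}=U_0\subset\cK$, Lemma \ref{lem_cross} gives $Q_0\subset\cK$. In particular, $z\in\cK$. If $\ell$ were not contained in $\cK$, its lowest point outside $\cK$ would contradict Lemma \ref{lem_step}. Thus $\cK$ is a neighborhood of $\ell$, and $A_1=A_2$ a.e.\ in $\cK$. The theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For a.e.\ $x'$, all points of $\overline\Omega\cap\ell_{x'}$ are regular for both coefficients, and all points of $\partial\Omega\cap\ell_{x'}$ are transversal. Let $x\in\Omega$ lie on such a line, and let $z$ be the first point of $\partial\Omega$ below $x$. By Theorem \ref{thm1}, applied to the segment from $z$ to $x$, we have $A_1=A_2$ a.e.\ in a neighborhood of $x$. Hence the largest open subset of $\Omega$ in which $A_1=A_2$ a.e.\ has full measure. The theorem is proved.
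\end{proof}

\appendix

\section{Unique continuation in one direction}

The argument below is the classical one of Morrey and Nirenberg \cite{MN}, applied to the derivatives in $x_1$ only.

\begin{proof}[Proof of Lemma \ref{lem_ucp}]
Write $u_k=D_1^ku$. Taking difference quotients in $x_1$ and using \eqref{cacc}, we see by induction that $u_k\in H^1_{\rm loc}(Q)$ and
$$
Lu_k=\Div\sum_{i=1}^k\binom ki(D_1^iA)Du_{k-i}.
$$
Let $\overline{B_{2r}(x_0)}\subset Q$ and fix $n\ge1$. For $0\le k\le n$, let $y_k$ be the $L_2$ norm of $Du_k$ in the ball with center $x_0$ and radius $2r-kr/n$. We have
$$
|u_k|\le|Du_{k-1}|,\qquad\binom ki|D_1^iA|\le C(Cn)^i.
$$
Hence \eqref{cacc}, with a cutoff function between two consecutive balls, gives
$$
y_k\le\frac{Nn}ry_{k-1}+NC\sum_{i=1}^k(Cn)^iy_{k-i},\qquad1\le k\le n.
$$
Choose $\kappa>C$, independent of $n$, so large that
$$
\frac N{r\kappa}+NC\sum_{i=1}^\infty(C/\kappa)^i\le1.
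$$
By induction, $y_k\le(\kappa n)^ky_0$. In particular,
$$
\|Du_n\|_{L_2(B_r(x_0))}\le(e\kappa)^nn!\,\|Du\|_{L_2(B_{2r}(x_0))}.
$$
Consequently, on each compact subset of $Q$ the $L_2$ norm of $D_1^nu$ is at most $C_1^{n+1}n!$, with $C_1$ independent of $n$. For any $\varphi\in C_0^\infty(B')$, the function
$$
t\mapsto\int_{B'}u(t,x')\varphi(x')\,dx'
$$
is therefore analytic in $(a,b)$. It vanishes in $(a,a')$, so it vanishes identically. The lemma is proved.
\end{proof}

\end{document}
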